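\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\gN}{\mathfrak N}
\newcommand{\gq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Oo}{\mathrm O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Nodal counts near the Courant bound on arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

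\begin{document}

\begin{abstract}
Let $n\geqslant 3$, and let $M$ be a closed hyperbolic $n$-manifold defined by a quadratic lattice. We prove that $M$ has Laplace eigenfunctions of arbitrarily large eigenvalue $\lambda^2$ with $\gg\lambda^{\delta_n}/(\log\lambda)^2$ nodal domains, where $\delta_n=n-\frac{2}{n-1}$ for odd $n$ and $\delta_n=n-1-\frac1{n-1}$ for even $n$. Courant's upper bound is $O(\lambda^n)$. The eigenfunctions are theta lifts from $\SL_2$. We show that they are almost radial around special points of large discriminant, by comparing a period relation with a variance estimate for the theta kernel.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The random wave model of quantum chaos predicts that an eigenfunction on a closed negatively curved manifold has about as many nodal domains as Courant's theorem allows. In dimension $n$, with eigenvalue $\lambda^2$, that theorem and Weyl's law give the upper bound $O(\lambda^n)$, and $\lambda^n$ is the expected order \cite{BS,NS2,In}. Lower bounds are difficult, because small perturbations can join nodal domains together. There are spherical harmonics of arbitrarily large degree with only two nodal domains \cite{Le}, and Hoffmann-Ostenhof has asked whether a manifold must carry even one sequence of eigenfunctions whose nodal count is unbounded; see \cite{JZ1,Zel}.

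In this paper we come close to the Courant exponent on arithmetic hyperbolic manifolds. Our main result, Theorem \ref{thm:main}, produces eigenfunctions with $\lambda^{n-2/(n-1)}$ nodal domains, up to logarithmic factors, in every odd dimension $n\geqslant3$. The gap between this exponent and the largest possible one tends to zero with $1/n$. In even dimensions we obtain the exponent $n-1-1/(n-1)$. The results are unconditional, and the manifold need not have any symmetry.

The nodal domains we find are balls of radius about one wavelength, centered at \emph{special points}, that is, points represented by rational vectors. Rudnick and Sarnak \cite{RS} discovered that theta lifts are large at a fixed special point. We need to control the shape of a single theta lift near a family of special points that is almost dense at the wavelength scale. There are three steps:
\begin{enumerate}[label=(\alph*)]
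\item\label{stepa} we compute the mean square of the periods over special points of growing discriminant, and show that one eigenfunction has large periods for many discriminants at once;
\item\label{stepb} we show, in a quantitative form, that these periods are carried by theta lifts;
\item\label{stepc} we bound the variance of a theta lift along a genus of special points, and on small spheres about those points.
\end{enumerate}
Theta lifts are sparse, so \ref{stepa} and \ref{stepb} force their mean value over a genus to be large. By \ref{stepc} this mean value dominates the fluctuations. Near most points of the genus the eigenfunction then looks like a multiple of the spherical function, whose nodal set consists of concentric spheres.

\section{Main results}

\subsection{Statement of main theorem}

Let $F$ be a totally real number field of degree $d$, with ring of integers $\cO$ and embeddings $\sigma_1,\dots,\sigma_d$. Let $(V,Q)$ be an anisotropic quadratic space over $F$ which has signature $(n,1)$ at $\sigma_1$ and is positive definite at $\sigma_2,\dots,\sigma_d$. We identify $\HH^n$ with the set of negative lines in $V\otimes_{\sigma_1}\R$. If $L\subset V$ is an $\cO$-lattice and $\Gamma$ is a torsion-free subgroup of finite index in $\Oo(L)$, then $M=\Gamma\backslash\HH^n$ is a closed hyperbolic manifold. We call such manifolds \emph{standard}.

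Every closed arithmetic hyperbolic manifold of even dimension is standard. In odd dimensions, every closed arithmetic hyperbolic manifold that contains a closed totally geodesic hypersurface has a standard finite cover. We do not assume that $\Gamma$ is a congruence subgroup.

We say that $\phi$ has \emph{frequency} $\lambda\geqslant0$ if $\Delta\phi=-\lambda^2\phi$. For real $\phi$, let $\mathcal N(\phi)$ be the number of connected components of $\{\phi\neq0\}$. Put
\[
\delta_n=n-\frac2{n-1}\quad(n\text{ odd}),\qquad \delta_n=n-1-\frac1{n-1}\quad(n\text{ even}).
\]

\begin{theorem}\label{thm:main}
Let $M$ be a standard hyperbolic manifold of dimension $n\geqslant3$. For every sufficiently large $T$ there is a real eigenfunction $\phi$ on $M$, of frequency $\lambda\asymp T$, such that
\[
\mathcal N(\phi)\gg\lambda^{\delta_n}(\log\lambda)^{-2}.
\]
\end{theorem}

We deduce this from a description of the local shape of $\phi$. Let $\varphi_\lambda(r)$ be the radial eigenfunction on $\HH^n$ of frequency $\lambda$, normalized by $\varphi_\lambda(0)=1$.

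\begin{theorem}\label{thm:local}
Let $M$ be as above, and fix $A\geqslant1$ and $0<\eta<1$. For every sufficiently large $T$ there are a real eigenfunction $\phi$ on $M$ of frequency $\lambda\asymp T$, and $\gg_{A,\eta}\lambda^{\delta_n}(\log\lambda)^{-2}$ disjoint embedded balls $B(x,A/\lambda)\subset M$, with the following property. For each ball there is a real number $c_x\neq0$ such that, throughout the ball,
\[
\lambda^{-k}\big|\nabla^k\big(\phi-c_x\varphi_\lambda(\dist(x,\cdot))\big)\big|\leqslant\eta|c_x|\qquad(k=0,1,2).
\]
\end{theorem}

\begin{remark}
For $A$ large and $\eta$ small, each of these balls contains any prescribed number of nested nodal components diffeomorphic to $S^{n-1}$, and a non-degenerate local extremum of $\phi$. The lower bound of Theorem \ref{thm:main} therefore holds for the number of such nests, and for the number of non-degenerate critical points.
\end{remark}

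\begin{remark}
Theorem \ref{thm:main} concerns a sparse sequence of eigenfunctions, and it does not reach the conjectured order $\lambda^n$.
\end{remark}

\subsection{Explicating the exponent}

The first values are $\delta_3=2$, $\delta_4=8/3$, $\delta_5=9/2$ and $\delta_7=20/3$. If $n$ is odd and $\lambda^2$ is the $j$-th eigenvalue, then Theorem \ref{thm:main} and Courant's theorem read
\[
j^{1-\frac{2}{n(n-1)}}(\log j)^{-2}\ll\mathcal N(\phi)\leqslant j.
\]

The following heuristic, which is not used in the proof, explains $\delta_n$. There are about $h=X^{(n-1)/2}$ special points with a given discriminant of norm $X$. The squared averages of the eigenfunctions over these points, summed over frequencies up to $T$, add up to about $T^n/h$. Only about $T^2$ theta lifts contribute, so each has squared average about $T^{n-2}/h$. We shall see that the fluctuations about the average have size $O(1)$. We may therefore take $h$ to be a small multiple of $T^{n-2}$, which means $X\asymp T^{2-2/(n-1)}$. For odd $n$ we can use about $X$ discriminants at once. For even $n$ the Hecke operators preserve the square class of the discriminant, and we can use about $X^{1/2}$. The resulting numbers of points, $Xh$ and $X^{1/2}h$, have order $T^{\delta_n}$.

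\subsection{Relation to literature}

Earlier lower bounds in negative curvature concern surfaces with a reflection or a boundary. Ghosh, Reznikov and Sarnak \cite{GRS} obtained $\lambda^{1/12-\epsilon}$ nodal domains for even Hecke--Maass forms on the modular surface under the Lindel\"of hypothesis. Jung \cite{Ju} obtained $\lambda^{1/8-\epsilon}$ unconditionally for almost all such forms, and \cite{Ki,Zen} contain more recent progress. Jung and Zelditch \cite{JZ1}, and Jang and Jung \cite{JJ}, proved that the nodal count tends to infinity on certain closed surfaces. These arguments count sign changes along the fixed curve of a reflection and then apply Euler's formula. They cannot give an exponent beyond half of Courant's, and the topological step is special to surfaces. Indeed, in dimension three Jung and Zelditch \cite{JZ2} found metrics for which almost all eigenfunctions have two nodal domains. We know of no published lower bound tending to infinity on a closed hyperbolic manifold of dimension $n\geqslant3$.

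Several of our tools come from earlier work. A dominant radial wave is the barrier that Nazarov and Sodin \cite{NS1} use to find nodal domains of random spherical harmonics. The relation between periods over special points and Fourier coefficients of theta lifts, and its comparison with the local Weyl law, are due to Rudnick and Sarnak \cite{RS} for $n=3$. They were extended to higher dimensions by Donnelly \cite{Do}, and to higher rank by Brumley and Marshall \cite{BM}. Those papers bound sup norms from below, using a fixed discriminant. Applying Bessel's inequality to a difference of two theta kernels, and estimating that difference on a Siegel set, is a technique of Khayutin, Nelson and Steiner \cite{KNS}; see also \cite{KS}. The main new ingredient here is the variance estimate, Proposition \ref{prop:variance}.

\subsection{Outline of the paper}

Section \ref{sec:notation} fixes notation. Sections \ref{sec:special} and \ref{sec:moments} contain the ingredients of Step \ref{stepa}, together with a lattice point count that is needed for Step \ref{stepc}. In Section \ref{sec:theta} we use Mehler's formula to build a theta kernel adapted to frequencies up to $T$. Steps \ref{stepb} and \ref{stepc} are carried out in Sections \ref{sec:period} and \ref{sec:variance}, and the theorems are proved in Section \ref{sec:proof}.

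\section{Notation}\label{sec:notation}

Implied constants, and positive constants $c,C$ whose values may change, depend only on $L$ and the choices fixed in this section, unless a subscript says otherwise. The parameter $T$ is large.

\subsection{Lattices}

We scale $Q$ so that $Q(L)\subset\cO$, and put $B(v,v')=Q(v+v')-Q(v)-Q(v')$. For $a\in F$ we write $a_i=\sigma_i(a)$ and $\Nm a=\prod|a_i|$. Dirichlet's unit theorem implies, for all $R_i>0$ and $0\neq q\in\cO$, that
\begin{equation}\label{box}
\text{a class modulo $q$ has $O(1+R_1\cdots R_d/\Nm q)$ elements $a$ with all $|a_i|\leqslant R_i$.}
\end{equation}

By a \emph{lattice} we mean a quadratic $\cO$-lattice $\Lambda=(\Lambda,Q)$ that is isometric to $L$ at every place. Let $\HH(\Lambda)$ be the space of negative lines in $\Lambda\otimes_{\sigma_1}\R$, and let $Y$ be the set of isometry classes of pairs $(\Lambda,x)$ with $x\in\HH(\Lambda)$. Then $Y$ is a finite disjoint union of compact hyperbolic orbifolds, one of which is $Y_L=\Oo(L)\backslash\HH^n$. We give $Y$ the hyperbolic measure.

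Given $x\in\HH(\Lambda)$, we write $v\in\Lambda\otimes_\Z\R$ as $(s,w)$. Here $s\in\R$ is the coordinate along $x$, defined up to sign, and $w$ is the component orthogonal to $x$, including the components at $\sigma_2,\dots,\sigma_d$. We normalize so that $\operatorname{tr}Q(v)=|w|^2-s^2$. As $Y$ is compact, $s^2+|w|^2\gg1$ for all non-zero $v\in\Lambda$. We put
\[
\|v\|_x^2=T^{-2}s^2+|w|^2.
\]
The formula for a hyperbolic rotation shows that
\begin{equation}\label{compare}
\|v\|_x\asymp_A\|v\|_{x'}\qquad\text{if }\dist(x,x')\leqslant A/T.
\end{equation}

\subsection{Spherical functions}

The mean of an eigenfunction $\phi$ of frequency $\lambda$ over the sphere of radius $r$ about $x$ is $\phi(x)\varphi_\lambda(r)$. The radial differential equation gives $|\varphi_\lambda|\leqslant1$ and then $|\varphi_\lambda'(r)|\leqslant\lambda^2r$. Hence
\begin{equation}\label{spherical}
1-\lambda^2r^2/2\leqslant\varphi_\lambda(r)\leqslant1.
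\end{equation}
For a radial function $k$ we write $\widehat k(\lambda)=\int_{\HH^n}k\varphi_\lambda$.

\subsection{Hecke operators}\label{sec:hecke}

Fix $D\in Q(L)$ with $D_1<0$. Call a prime of $F$ \emph{bad} if it divides $2D$ or the different, or if $L$ is not unimodular there. Let $\gN$ be a sufficiently high power of the product of the bad primes. In particular, any element congruent to $1$ modulo $\gN$ is the square of a unit at every bad prime.

Consider the prime ideals of sufficiently large norm that have a totally positive generator $\varpi\equiv1\pmod\gN$. For each of them we fix one such generator whose conjugates are all $\asymp(\Nm\varpi)^{1/d}$, and we call it an \emph{admissible prime}. By the prime ideal theorem for ray classes, there are $\gg P/\log P$ admissible primes with norm in $[P/2,P]$ when $P$ is large.

Let $\varpi$ be admissible. We define the \emph{$\varpi$-neighbors} of a lattice $\Lambda$ according to the parity of $n$.

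If $n$ is even, they are Kneser's neighbors. There is one for each isotropic line $\mathfrak l\subset\Lambda/\varpi\Lambda$, namely
\[
\Lambda'=\cO\varpi^{-1}v_0+\{v\in\Lambda:B(v,v_0)\in\varpi\cO\},
\]
where $v_0\in\Lambda$ is any lift of a generator of $\mathfrak l$ with $\varpi^2\mid Q(v_0)$.

If $n$ is odd, the Hilbert symbol of $\varpi$ and the signed discriminant of $V$ is trivial away from $\varpi$, and hence also at $\varpi$. Thus $\Lambda/\varpi\Lambda$ is split. The neighbors are the lattices $(\Lambda',\varpi^{-1}Q)$, where $\Lambda'/\varpi\Lambda$ is a maximal isotropic subspace of $\Lambda/\varpi\Lambda$. They lie in the genus of $L$, because $\varpi$ is a square at the bad and real places, and at all other places unimodular lattices are classified by rank and determinant.

In both cases $\HH(\Lambda')=\HH(\Lambda)$, and the neighbor relation is symmetric. For odd $n$ this uses the isometry $(\varpi\Lambda,\varpi^{-2}Q)\simeq(\Lambda,Q)$. Let $H_\varpi f(\Lambda,x)$ be the average of $f(\Lambda',x)$ over the neighbors. The operators $H_\varpi$ are self-adjoint on $L^2(Y)$, and commute with each other and with $\Delta$.

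Finally, we put
\[
\nu=1\quad(n\text{ odd}),\qquad\nu=2\quad(n\text{ even}),\qquad h(m)=(\Nm m)^{\nu(n-1)/2}.
\]

\section{Special points}\label{sec:special}

Throughout, $m$ is a product of at most two admissible primes, which may be equal.

\subsection{Definition and spacing}

Let $\cP_m$ be the set of isometry classes of pairs $(\Lambda,u)$, where $u\in\Lambda$ satisfies $Q(u)=m^\nu D$ and $u\notin\varpi\Lambda$ for each $\varpi\mid m$. Such a vector spans a negative line $x_u\in\HH(\Lambda)$. The map $(\Lambda,u)\mapsto(\Lambda,x_u)$ is injective on $\cP_m$, since $-1\in\Oo(\Lambda)$, and we regard $\cP_m$ as a subset of $Y$. These subsets are disjoint for different $m$. Indeed, $u$ is primitive at every admissible prime, so the line $x_u$ determines the valuation of $Q(u)$ there.

\begin{lemma}\label{lem:spacing}
If $u,u'\in\Lambda$ satisfy $Q(u)=Q(u')=m^\nu D$ and $u'\neq\pm u$, then $\dist(x_u,x_{u'})\gg(\Nm m)^{-\nu/2}$.
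\end{lemma}

\begin{proof}
Let $r>0$ be the distance, and put $E=m^\nu D$ and $a=B(u,u')-2E\in\cO$. After changing the sign of $u'$ if necessary, we have $|a_1|=2|E_1|(\cosh r-1)\neq0$. For $i\geqslant2$ the Cauchy--Schwarz inequality gives $|a_i|\leqslant4E_i$. Hence $1\leqslant\Nm a\ll(\cosh r-1)\Nm E$.
\end{proof}

In particular $\cP_m$ is finite. The automorphism group of a pair $z=(\Lambda,u)$ is a finite subgroup of $\mathrm{GL}_{d(n+1)}(\Z)$, so its order is bounded. We define a probability measure $Z_m$ on $\cP_m$ by
\[
W_m=\sum_{z\in\cP_m}\frac1{|\Aut z|},\qquad Z_m(f)=\frac1{W_m}\sum_{z\in\cP_m}\frac{f(z)}{|\Aut z|}.
\]
For a radial function $k$ of rapid decay, let $G_{m,k}(\Lambda,x)=\sum_uk(\dist(x,x_u))$, where the sum is over all $u$ with $(\Lambda,u)\in\cP_m$. If $\phi$ is an eigenfunction on $Y$ of frequency $\lambda$, unfolding gives
\begin{equation}\label{unfold}
\int_YG_{m,k}\,\phi=2W_m\,\widehat k(\lambda)\,Z_m(\phi).
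\end{equation}

\subsection{The action of the Hecke operators}

\begin{lemma}\label{lem:recursion}
Let $\varpi$ be admissible, of norm $p$. There are numbers $\beta\asymp h(\varpi)^{-1}$ and $0\leqslant b_0,b_1\ll1/p$, with $b_0-b_1\ll\beta^{1/2}$, such that
\begin{align}
Z_m(H_\varpi f)&=b_0Z_m(f)+(1-b_0)Z_{m\varpi}(f),\label{rec1}\\
Z_\varpi(H_\varpi f)&=\beta Z_1(f)+b_1Z_\varpi(f)+(1-\beta-b_1)Z_{\varpi^2}(f).\label{rec2}
\end{align}
In \eqref{rec1}, $m$ is $1$ or an admissible prime other than $\varpi$. Moreover, $W_m\asymp h(m)$ for every product $m$ of at most two admissible primes.
\end{lemma}

\begin{proof}
Take $(\Lambda,u)\in\cP_{m\varpi^k}$ with $\varpi\nmid m$, and a uniformly random neighbor $\Lambda'$. Let $u'$ be the multiple of $u$ by a power of $\varpi$ that lies in $\Lambda'\setminus\varpi\Lambda'$. Then $(\Lambda',u')\in\cP_{m\varpi^{k'}}$ for some $k'$. We compute the distribution of $k'$.

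Suppose $n$ is odd. If $u\notin\Lambda'$ then $u'=\varpi u$ and $k'=k+1$. If $u\in\Lambda'$ then $u'=u$ and $k'=k-1$. The second case requires $k\geqslant1$. Its probability is then the proportion of maximal isotropic subspaces that contain a given isotropic line, which is $\beta=(p^{(n-1)/2}+1)^{-1}$. We put $b_0=b_1=0$.

Suppose $n$ is even. There are $(p^n-1)/(p-1)$ isotropic lines $\mathfrak l$, and we let $\beta$ be the reciprocal of this number. If $\mathfrak l$ is not orthogonal to $u$, then $u'=\varpi u$ and $k'=k+1$. If $u$ spans $\mathfrak l$, which requires $k\geqslant1$, then $u'=\varpi^{-1}u$ and $k'=k-1$. Otherwise $u'=u$ and $k'=k$. The number of isotropic lines orthogonal to $u$ is $(p^{n-1}-1)/(p-1)$ if $k\geqslant1$. If $k=0$ it differs from this by $\pm p^{n/2-1}$, and the sign depends only on $\varpi$ because $Q(u)/D$ is a square. So the probability that $k'=k$ is a number $b_0$ for $k=0$ and a number $b_1$ for $k\geqslant1$. Both are $O(1/p)$, and $b_0-b_1\ll p^{-n/2}\ll\beta^{1/2}$.

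In both cases the transition probability $\Pr(k\to k')$ does not depend on the pair. For pairs $z,z'$ we have
\[
\frac{\Pr(z\to z')}{|\Aut z|}=\frac{\Pr(z'\to z)}{|\Aut z'|}.
\]
Indeed, after multiplication by the number of neighbors, both sides count the neighboring configurations of type $(z,z')$ up to isometry, each weighted by the inverse order of its automorphism group. Summing over $z\in\cP_{m\varpi^k}$ shows that one step carries $Z_{m\varpi^k}$ to $\sum_{k'}\Pr(k\to k')Z_{m\varpi^{k'}}$. This gives \eqref{rec1} and \eqref{rec2}. Summing over $z'$ as well gives
\[
W_{m\varpi^k}\Pr(k\to k+1)=W_{m\varpi^{k+1}}\,\beta,
\]
and the estimate for $W_m$ follows.
\end{proof}

\subsection{Genera of special points}

Two pairs in $\cP_m$ belong to the same \emph{genus} if they are isometric, as pairs, at every finite place.

\begin{lemma}\label{lem:genus}
Every genus in $\cP_m$ meets $Y_L$ in a set of $Z_m$-measure $\gg1$.
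\end{lemma}

\begin{proof}
At a prime that is not bad, primitive vectors of equal norm are equivalent, by Witt's theorem for unimodular lattices. The genus of $(\Lambda,u)$ is therefore determined by the classes of the pairs $(\Lambda_\gq,u/\sqrt{m^\nu})$ at the bad primes $\gq$. These classes do not change under the random step in the proof of Lemma \ref{lem:recursion}. As the transition probabilities do not depend on the pair, the classes have the same distribution under $Z_m$ as under $Z_1$. So every genus has measure $\gg1$.

It remains to see that a genus is divided equally among the components of $Y$. This is an argument of Kneser \cite{Kn}. Write $G=\Oo(\Lambda\otimes F)$ and $G_u=\Oo(u^\perp)$, and let $K\subset G(\A_f)$ be the stabilizer of $\Lambda$. The genus, with its weights, is the image of $G_u(F)\backslash G_u(\A_f)$ with its invariant measure. The set of components of $Y$ is $G(F)\backslash G(\A_f)/K$. By strong approximation \cite[\S104]{OM} this is the finite abelian group $G(\A_f)/G(F)G'K$, where $G'$ is the adelic spinor kernel. Since $\dim u^\perp=n\geqslant3$, the determinant and spinor norm take all possible pairs of values on each $G_u(F_\gq)$ \cite[91:6]{OM}. Hence $G_u(\A_f)$ surjects onto this finite group, and the invariant measure maps to the uniform measure.
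\end{proof}

\subsection{Lattice points near a special line}

For $\rho>0$, let $C_\rho(\Lambda,x)$ be the number of $v\in\Lambda$ with $\|v\|_x\leqslant\rho$ whose image at $\sigma_1$ does not lie on the line $x$. If $x=x_u$, the last condition says that $v\notin Fu$.

\begin{lemma}\label{lem:count}
Let $m$ be a product of two distinct admissible primes, and put $X=(\Nm m)^\nu$. Then
\[
Z_m(C_\rho)\ll\rho^{d(n-1)}(1+\rho^d)(X^{1/2}+\rho^dT),
\]
and $Z_m(C_\rho)=0$ if $\rho\leqslant cX^{-1/(2d)}$.
\end{lemma}

\begin{proof}
Write $m=\varpi\varpi'$. By \eqref{rec1} and positivity, $Z_m(C_\rho)\ll Z_1(H_\varpi H_{\varpi'}C_\rho)$. We may therefore fix one of the finitely many pairs $(\Lambda_0,u)\in\cP_1$, and average over the lattices reached from it in two steps. When $n$ is even we replace each neighbor $\Lambda'$ by the isometric lattice $(\varpi\Lambda',\varpi^{-2}Q)$, and likewise for $\varpi'$. In either case we reach $(\Lambda,m^{-\nu}Q)$, where $m^\nu\Lambda_0\subset\Lambda\subset\Lambda_0$ and the completions of $\Lambda$ at $\varpi$ and $\varpi'$ are independent.

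Fix an orthogonal basis $e_0,\dots,e_n$ of $\Lambda_0\otimes F$ with $e_0\in Fu$ and $\Lambda_0\subset\bigoplus\cO e_i$. At an admissible prime it is a basis of $\Lambda_0$, and the $Q(e_i)$ are units. Put $E=\bigoplus_{i\geqslant1}\cO e_i$ and $R=\rho X^{1/(2d)}$. A vector that we count has the form $v=ae_0+y$, with $a\in\cO$ and $0\neq y\in E$. All conjugates of the coordinates of $y$ are $O(R)$, which proves the last assertion of the lemma. Also $a_1\ll TR$ and $a_i\ll R$ for $i\geqslant2$. By \eqref{box}, each class modulo $m^\nu$ contains
\begin{equation}\label{acount}
O(1+\rho^dTX^{-1/2})
\end{equation}
possible values of $a$.

Let $f_\varpi(y)$ be the sum, over $a$ modulo $\varpi^\nu$, of the probability that $ae_0+y$ lies in $\Lambda$ locally at $\varpi$. With $p=\Nm\varpi$, we claim that
\begin{equation}\label{localprob}
f_\varpi(y)\ll h(\varpi)^{-1}\big(1+p^{\nu-1}\mathbf 1_{\varpi\mid Q(y)}+p^{n-1}\mathbf 1_{y\in\varpi E}\big).
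\end{equation}
If $v$ is primitive at $\varpi$, then it lies in $\Lambda$ with probability at most $\beta$, and only if $\varpi^\nu\mid a^2Q(e_0)+Q(y)$. This congruence has at most two solutions $a$ if $\varpi\nmid Q(y)$, and at most $p^{\nu-1}$ otherwise. If $v$ is not primitive, then $y\in\varpi E$ and $\varpi\mid a$. For odd $n$ this leaves one class of $a$. For even $n$ it leaves $p$ classes, and $v\in\Lambda$ requires $\mathfrak l$ to be orthogonal to $\varpi^{-1}v$. That event has probability $O(1/p)$ for all but at most one class. The imprimitive vectors thus contribute $O(\mathbf 1_{y\in\varpi E})$, which proves \eqref{localprob}.

We multiply the bounds \eqref{localprob} for $\varpi$ and $\varpi'$ and expand. The terms are indexed by the pairs of divisors $q,q'$ of $m$ with $qq'\mid m$. Each is
\[
h(m)^{-1}(\Nm q)^{n-1}(\Nm q')^{\nu-1}
\]
times the indicator function of the conditions $y\in qE$ and $q'\mid Q(y)$. Write $y=qy'$. If such a $y\neq0$ exists then $R^d\gg\Nm q$, so there are $O((R^d/\Nm q)^{n-1})$ choices for the first $n-1$ coordinates of $y'$. The last coordinate then lies in at most four classes modulo $q'$, so it has $O(1+R^d/\Nm(qq'))$ values. Since $(\Nm m)^{\nu-1}\leqslant X^{1/2}$ and $h(m)=X^{(n-1)/2}$, we obtain
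\[
\sum_yf_\varpi(y)f_{\varpi'}(y)\ll h(m)^{-1}R^{d(n-1)}(X^{1/2}+R^d)=\rho^{d(n-1)}(1+\rho^d)X^{1/2}.
\]
Multiplying by \eqref{acount} completes the proof.
\end{proof}

\section{Mean square estimates for periods}\label{sec:moments}

Let $\{\phi_j\}_{j\geqslant0}$ be an orthonormal basis of $L^2(Y)$ consisting of real joint eigenfunctions of $\Delta$ and the $H_\varpi$, with $\phi_0$ constant. We make a specific choice of basis in Section \ref{sec:basis}. Let $\lambda_j$ be the frequency of $\phi_j$.

\begin{lemma}\label{lem:weyl}
If $S\geqslant C(\Nm m)^{\nu/2}$, then $\sum_{\lambda_j\leqslant S}Z_m(\phi_j)^2\asymp S^n/h(m)$.
\end{lemma}

\begin{proof}
Let $k(r)=k_0(r/r_0)$, where $k_0\geqslant0$ is a fixed even bump function supported in $[-1,1]$, and $r_0\leqslant c(\Nm m)^{-\nu/2}$. By Lemma \ref{lem:spacing}, the terms of $G_{m,k}$ have disjoint supports, except that $u$ and $-u$ give the same term. Hence $\int_YG_{m,k}^2=4W_m\int k^2$, and similarly for the gradient. Parseval's identity and \eqref{unfold} give
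\[
\sum_j\widehat k(\lambda_j)^2Z_m(\phi_j)^2=\frac1{W_m}\int k^2,\qquad
\sum_j\lambda_j^2\,\widehat k(\lambda_j)^2Z_m(\phi_j)^2=\frac1{W_m}\int|\nabla k|^2.
\]
Here $\int k\asymp\int k^2\asymp r_0^n$ and $\int|\nabla k|^2\ll r_0^{n-2}$.

For the upper bound we take $r_0=1/S$. Then $\widehat k(\lambda)\geqslant\frac12\int k$ for $\lambda\leqslant S$, by \eqref{spherical}. For the lower bound we take $r_0$ to be a large multiple of $1/S$. The second identity then shows that the terms with $\lambda_j>S$ make up at most half of the first sum, and we conclude using $|\widehat k|\leqslant\int k$.
\end{proof}

We define normalized Hecke eigenvalues $a_j(\varpi)\in\R$ by
\[
(H_\varpi-b_0)\phi_j=(1-b_0)\,h(\varpi)^{-1/2}a_j(\varpi)\,\phi_j.
\]
For $\varpi\neq\varpi'$, equation \eqref{rec1} gives
\begin{equation}\label{mult}
Z_\varpi(\phi_j)=\frac{a_j(\varpi)}{h(\varpi)^{1/2}}Z_1(\phi_j),\qquad
Z_{\varpi\varpi'}(\phi_j)=\frac{a_j(\varpi)a_j(\varpi')}{h(\varpi\varpi')^{1/2}}Z_1(\phi_j).
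\end{equation}

\begin{lemma}\label{lem:moments}
If $S\geqslant C(\Nm\varpi)^\nu$, then
\[
\sum_{\lambda_j\leqslant S}a_j(\varpi)^2Z_1(\phi_j)^2\gg S^n,\qquad\sum_{\lambda_j\leqslant S}a_j(\varpi)^4Z_1(\phi_j)^2\ll S^n.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{mult} and Lemma \ref{lem:weyl}. For the second, \eqref{rec2} gives
\begin{align*}
|a_j(\varpi)^2Z_1(\phi_j)|&=\frac{h(\varpi)}{1-b_0}\,\big|Z_\varpi\big((H_\varpi-b_0)\phi_j\big)\big|\\
&\ll|Z_1(\phi_j)|+h(\varpi)^{1/2}|Z_\varpi(\phi_j)|+h(\varpi^2)^{1/2}|Z_{\varpi^2}(\phi_j)|.
\end{align*}
We square this and apply Lemma \ref{lem:weyl} to each term.
\end{proof}

\section{The theta kernel}\label{sec:theta}

\subsection{The Weil representation}

Let $\A$ be the adele ring of $F$, and let $\psi$ be the character of $F\backslash\A$ whose archimedean part is $\exp(2\pi i\operatorname{tr}(\cdot))$. Let $\widetilde G$ be the metaplectic double cover of $\SL_2(\A)$, and put $[\widetilde G]=\SL_2(F)\backslash\widetilde G$. For $b\in\A$ and $t\in\R_{>0}^d$ we write
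\[
\mathbf n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad\mathbf a(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad|t|=t_1\cdots t_d.
\]
The Weil representation $\omega$ of $\widetilde G$ on the Schwartz space of $\Lambda\otimes\A$ commutes with isometries, and satisfies
\[
\omega(\mathbf n(b)\mathbf a(t))\Phi(v)=\psi(bQ(v))\,|t|^{(n+1)/2}\,\Phi(tv).
\]
Summation over $\Lambda\otimes F$ is invariant under $\SL_2(F)$ \cite{We}.

\subsection{The archimedean test function}

Let $\mathsf h_k$ be the orthonormal Hermite functions on $\R$, scaled so that $\mathsf h_0(s)=\sqrt2\,e^{-2\pi s^2}$. Each function $\mathsf h_k(s)e^{-2\pi|w|^2}$ is an eigenvector for the preimage $\widetilde K_\infty$ of $\mathrm{SO}(2)^d$. Put $\varrho=(T^2-1)/(T^2+1)$, and define a function with values in $\ell^2$ by
\[
\alpha(s,w)=(1-\varrho^2)^{1/4}\,e^{-2\pi|w|^2}\big(\varrho^{k/2}\mathsf h_k(s)\big)_{k=0,2,4,\dots}.
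\]
Then $\widetilde K_\infty$ acts on $\alpha$ through diagonal unitary operators on $\ell^2$. Mehler's formula gives
\begin{equation}\label{mehler}
\langle\alpha(s,w),\alpha(s',w')\rangle=\cM(s,s')\,e^{-2\pi|w|^2-2\pi|w'|^2},
\end{equation}
where
\[
\cM(s,s')=\sum_\pm\exp\big(-\pi T^{-2}(s\pm s')^2-\pi T^2(s\mp s')^2\big).
\]
The point of this choice is that the kernel \eqref{mehler} is positive, and concentrated near $s'=\pm s$.

For $x\in\HH(\Lambda)$ we write $\alpha_x(v)=\alpha(s,w)$. Let $\widehat\Lambda$ be the closure of $\Lambda$ in $\Lambda\otimes\A_f$. The theta kernel is the $\ell^2$-valued function on $[\widetilde G]\times Y$ given by
\[
\Theta(g;\Lambda,x)=\sum_{v\in\Lambda\otimes F}\omega(g)(\alpha_x\otimes\mathbf 1_{\widehat\Lambda})(v).
\]
For a subspace $U\subset\Lambda\otimes F$, let $\Theta^U$ be the same sum with the terms $v\in U$ omitted.

\subsection{A bound on Siegel sets}

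By reduction theory, $[\widetilde G]$ is covered by a Siegel set $\mathfrak S$ of elements $g=\mathbf n(b)\mathbf a(t)\kappa g_f$. Here $\kappa\in\widetilde K_\infty$, the adele $b$ and the finite-adelic element $g_f$ range over compact sets, and $t_i\asymp t_1\gg1$ for all $i$. The factor of the Haar measure corresponding to $t$ is $|t|^{-2}d^\times t$.

\begin{lemma}\label{lem:siegel}
For $g\in\mathfrak S$ we have
\[
\|\Theta^U(g;\Lambda,x)\|_{\ell^2}^2\ll|t|^{n+1}\sum_{v\in\Lambda\setminus U}\exp(-ct_1^2\|v\|_x^2).
\]
\end{lemma}

\begin{proof}
The functions $\omega(g_f)\mathbf 1_{\widehat\Lambda}$ are uniformly bounded, and supported in $q^{-1}\widehat\Lambda$ for a fixed integer $q\geqslant1$. The element $\kappa$ does not affect the norm. As \eqref{mehler} is positive, the left-hand side is
\[
\ll|t|^{n+1}\sum_{v,v'\in q^{-1}\Lambda\setminus U}\cM(t_1s,t_1s')\,e^{-2\pi|tw|^2-2\pi|tw'|^2}.
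\]
For $T\geqslant2$ we have $\cM(s,s')\leqslant e^{-2\pi s^2/T^2}\sum_\pm e^{-\pi(s\mp s')^2}$. Since $q^{-1}\Lambda$ is uniformly discrete and $t_i\gg1$,
\[
\sum_{v'\in q^{-1}\Lambda}e^{-\pi t_1^2(s\mp s')^2-2\pi|tw'|^2}\ll1
\]
uniformly in $s$. The remaining sum over $v$ has the required form, after replacing $v$ by $v/q$.
\end{proof}

\subsection{Choice of basis}\label{sec:basis}

Let $\mathfrak H=L^2([\widetilde G];\ell^2)$. We regard it as a real Hilbert space, by taking the real part of the inner product. The term $v=0$ of $\Theta(g;z)$ does not depend on $z\in Y$. Lemma \ref{lem:siegel} with $U=0$ therefore shows that $\Theta(\cdot\,;z)-\Theta(\cdot\,;z')$ decays rapidly on $\mathfrak S$, and defines a continuous map $Y\times Y\to\mathfrak H$. For $f\in L^2(Y)$ of mean zero we obtain the theta lift
\[
\theta(f)=\int_Y\Theta(\cdot\,;z)f(z)\,dz\in\mathfrak H.
\]
Its constant term vanishes, because $V$ is anisotropic.

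\begin{lemma}\label{lem:orth}
Let $\phi,\phi'$ be joint eigenfunctions of mean zero whose eigenvalues differ for $\Delta$ or for some $H_\varpi$. Then $\theta(\phi)$ and $\theta(\phi')$ are orthogonal.
\end{lemma}

\begin{proof}
It suffices to show that each of these operators, applied to $\Theta$ in the variable $z$, agrees with an operator in the variable $g$ that is normal on cusp forms.

In the Weil representation at $\sigma_1$, the Casimir element of $\mathfrak o(n,1)$ acts as a real affine function of the Casimir element of $\mathfrak{sl}_2$ \cite[\S1]{Sh}. This deals with $\Delta$.

For $H_\varpi$ with $n$ even, we use a theorem of Howe \cite[Theorem 7.1]{Ho}; see also \cite[Chapitre 5]{MVW}. It states that the two spherical Hecke algebras of an unramified dual pair act by the same algebra of operators on the vectors of the Weil representation that are fixed by both maximal compact subgroups. So $H_\varpi$ acts on $\Theta$ as an element of the genuine spherical Hecke algebra of $\widetilde G$ at $\varpi$. That algebra is commutative and closed under adjoints, so its elements are normal.

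For $n$ odd we verify Eichler's commutation relation \cite{Ei} directly. In this case $\omega$ factors through $\SL_2(\A)$. As $\gN$ is a high power of the bad primes, $\mathbf 1_{\widehat\Lambda}$ is fixed by the principal congruence subgroup of level $\gN$. By strong approximation we may view $\Theta$ as a function on $\Gamma(\gN)\backslash\SL_2(\R)^d$. Let $\Sigma$ be the set of matrices over $\cO$ of determinant $\varpi$ that are congruent to $1$ modulo $\gN$, and put
\[
H'\Psi(g)=\sum_{\gamma\in\Gamma(\gN)\backslash\Sigma}\Psi(\varpi^{-1/2}\gamma g).
\]
This operator is self-adjoint, since $\Sigma$ is stable under $\gamma\mapsto\varpi\gamma^{-1}$. Coset representatives are $\left(\begin{smallmatrix}\varpi&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&b\\0&\varpi\end{smallmatrix}\right)$ for $b\in\gN/\varpi\gN$. Writing $p=\Nm\varpi$ and summing over $b$, we find
\[
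H'\Theta(g;\Lambda,x)=p^{(3-n)/4}\sum_{v\in\Lambda}\big(\mathbf 1_{\varpi\mid Q(v)}+p^{(n-1)/2}\mathbf 1_{v\in\varpi\Lambda}\big)(\omega(g)\alpha_x)(\varpi^{-1/2}v).
\]
The factor in parentheses is $\beta^{-1}$ times the probability that $v$ lies in a random neighbor. Hence $H'\Theta=p^{(3-n)/4}\beta^{-1}H_\varpi\Theta$.
\end{proof}

By Lemma \ref{lem:orth} we may choose the basis of Section \ref{sec:moments} so that the vectors $\theta(\phi_j)$, $j\geqslant1$, are orthogonal: in each joint eigenspace we diagonalize the quadratic form $\|\theta(f)\|^2$. The choice may depend on $T$. We put
\[
w_j=\|\theta(\phi_j)\|^2\qquad(j\geqslant1).
\]

\begin{lemma}\label{lem:bessel}
For $z,z'\in Y$ we have $\sum_{j\geqslant1}w_j\big(\phi_j(z)-\phi_j(z')\big)^2\leqslant\|\Theta(\cdot\,;z)-\Theta(\cdot\,;z')\|^2$.
\end{lemma}

\begin{proof}
The function $z\mapsto\langle\Theta(\cdot\,;z)-\Theta(\cdot\,;z'),\theta(\phi_j)\rangle$ is continuous and vanishes at $z'$. Its inner product with $\phi_i$ is $w_j\delta_{ij}$ for $i\geqslant1$. It therefore equals $w_j(\phi_j(z)-\phi_j(z'))$, and the lemma is Bessel's inequality.
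\end{proof}

\section{Period relation}\label{sec:period}

The following identity is the period relation of Rudnick and Sarnak \cite{RS}, written for our kernel. See \cite{BM} for its adelic form in general rank. For $t\in\R_{>0}^d$ we put $\tau=t_1|D_1|^{1/2}$ and
\[
k_t(r)=\cM(\tau\cosh r,\tau)\exp\Big(-2\pi\tau^2\sinh^2r-2\pi\sum_{i\geqslant2}t_i^2D_i\Big).
\]

\begin{lemma}\label{lem:period}
For $j\geqslant1$, and with the probability measure on $F\backslash\A$,
\[
\int_{F\backslash\A}\big\langle\theta(\phi_j)(\mathbf n(b)\mathbf a(t)),\alpha(\tau,0)\big\rangle_{\ell^2}\,\psi(-bD)\,db=2W_1|t|^{(n+1)/2}\,\widehat k_t(\lambda_j)\,Z_1(\phi_j).
\]
\end{lemma}

\begin{proof}
The integral over $b$ picks out the terms $u\in\Lambda$ of $\Theta$ with $Q(u)=D$. If $r=\dist(x,x_u)$, then $u$ has $|s|=|D_1|^{1/2}\cosh r$, and the part of $w$ at $\sigma_1$ has length $|D_1|^{1/2}\sinh r$. So $\langle\alpha_x(tu),\alpha(\tau,0)\rangle=k_t(r)$ by \eqref{mehler}. The sum over $u$ is $G_{1,k_t}$, and we apply \eqref{unfold}.
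\end{proof}

We need to know that an eigenfunction with a large period has a theta lift that is not too small.

\begin{prop}\label{prop:distinction}
There is $0<c_0\leqslant1$ such that, for $0<\lambda_j\leqslant c_0T$, the period $Z_1(\phi_j)$ vanishes whenever $w_j=0$, and
\[
\sum_{\substack{0<\lambda_j\leqslant c_0T\\ w_j\neq0}}\frac{Z_1(\phi_j)^2}{w_j}\ll T^{n+1}.
\]
\end{prop}

\begin{proof}
Let $\mathcal T=[T,2T]\times[1,2]^{d-1}$. For $t\in\mathcal T$ we have $k_t(r)\gg1$ when $r\leqslant1/T$, and $0\leqslant k_t(r)\leqslant2\exp(-cT^2\sinh^2r)$ for all $r$. By \eqref{spherical}, if $c_0$ is small then
\begin{equation}\label{khat}
\widehat k_t(\lambda)\geqslant cT^{-n}-C\lambda^2T^{-n-2}\gg T^{-n}\qquad(\lambda\leqslant c_0T).
\end{equation}
The first assertion now follows from Lemma \ref{lem:period}.

Let $\Sigma$ be the sum to be estimated, and put $f=\sum w_j^{-1}Z_1(\phi_j)\phi_j$, with the same range of summation. Then $\|\theta(f)\|^2=\Sigma$. The function $\|\theta(f)(g)\|_{\ell^2}$ is right invariant under $\widetilde K_\infty$ and under a fixed compact open subgroup $K_f$.

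Let $b$ range over a compact fundamental domain for $F\backslash\A$, and let $t$ range over $\mathcal T$. The resulting set $\{\mathbf n(b)\mathbf a(t)\}\widetilde K_\infty K_f$ maps to $[\widetilde G]$ with bounded multiplicity. Indeed, as $|t|\geqslant T$, an element of $\SL_2(F)$ that identifies two of its points is upper triangular. Its diagonal entries are then units with bounded conjugates, and its upper right entry is determined by these and by the point. Therefore
\[
\Sigma\gg\int_{\mathcal T}\int_{F\backslash\A}\|\theta(f)(\mathbf n(b)\mathbf a(t))\|_{\ell^2}^2\,db\,|t|^{-2}d^\times t.
\]
We have $\|\alpha(\tau,0)\|^2\leqslant2$. By the Cauchy--Schwarz inequality, Lemma \ref{lem:period} and \eqref{khat}, the inner integral is $\gg|t|^{n+1}(T^{-n}\Sigma)^2$. Thus $\Sigma\gg T^{-n-1}\Sigma^2$, as required.
\end{proof}

\section{Variance along a genus}\label{sec:variance}

Fix $A\geqslant1$. For $z=(\Lambda,u)\in\cP_m$, let $\overline\phi_j(z)$ be the average of $\phi_j$ over the genus of $z$, with respect to $Z_m$. We define a function on $\HH(\Lambda)$ by
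\[
E_{j,z}(x)=\phi_j(\Lambda,x)-\overline\phi_j(z)\,\varphi_{\lambda_j}(\dist(x,x_u)),
\]
and we put
\[
\cR_j(z)=\max_{k\leqslant2}\ \sup_{B(x_u,A/T)}T^{-k}|\nabla^kE_{j,z}|.
\]

\begin{prop}\label{prop:variance}
Let $m$ be a product of two distinct admissible primes, and suppose that $X=(\Nm m)^\nu\leqslant T^{2-2/(n-1)}$. Then
\[
\sum_{0<\lambda_j\leqslant T}w_j\,Z_m(\cR_j^2)\ll_AT.
\]
\end{prop}

\begin{proof}
All constants in this proof may depend on $A$. Let $z=(\Lambda,u)$ and $z'=(\Lambda',u')$ belong to the same genus. Take $x\in\HH(\Lambda)$ and $x'\in\HH(\Lambda')$ with
\[
\dist(x,x_u)=\dist(x',x_{u'})\leqslant2A/T.
\]
There is an isometry $\Lambda\otimes\A\to\Lambda'\otimes\A$ that takes $\widehat\Lambda$ to $\widehat\Lambda'$, $u$ to $u'$, and $x$ to $x'$. At the finite places this is the definition of a genus, and at the real places it is Witt's theorem. Since $\omega$ commutes with isometries, the term $au$ of $\Theta(g;\Lambda,x)$ equals the term $au'$ of $\Theta(g;\Lambda',x')$ for every $a\in F$. These terms cancel, so that
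\[
\Theta(g;\Lambda,x)-\Theta(g;\Lambda',x')=\Theta^{Fu}(g;\Lambda,x)-\Theta^{Fu'}(g;\Lambda',x').
\]

We apply Lemma \ref{lem:siegel} to each term on the right. By \eqref{compare} we may replace the norms at $x$ and $x'$ by those at $x_u$ and $x_{u'}$. We then integrate over $\mathfrak S$, using
\[
\int_{t_1\gg1}t_1^{d(n-1)}e^{-ct_1^2\rho^2}\,\frac{dt_1}{t_1}\ll\rho^{-d(n-1)}e^{-c'\rho^2}.
\]
Together with Lemma \ref{lem:bessel}, this gives
\begin{equation}\label{twopoint}
\sum_{j\geqslant1}w_j\big(\phi_j(\Lambda,x)-\phi_j(\Lambda',x')\big)^2\ll\mathcal D(z)+\mathcal D(z'),
\end{equation}
where
\[
\mathcal D(z)=\sum_{v\in\Lambda\setminus Fu}\|v\|_{x_u}^{-d(n-1)}\exp(-c\|v\|_{x_u}^2).
\]
We divide this sum into dyadic ranges $\|v\|_{x_u}\asymp\rho$. By Lemma \ref{lem:count},
\begin{equation}\label{Dmean}
Z_m(\mathcal D)\ll\sum_{\substack{\rho\text{ dyadic}\\ \rho\gg X^{-1/(2d)}}}e^{-c\rho^2}(1+\rho^d)(X^{1/2}+\rho^dT)\ll X^{1/2}\log T+T\ll T.
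\end{equation}

Now fix $z$ and $x$. We average $z'$ over the genus of $z$, and $x'$ over the sphere of radius $\dist(x,x_u)$ about $x_{u'}$. By the mean value property, the average of $\phi_j(\Lambda,x)-\phi_j(\Lambda',x')$ is $E_{j,z}(x)$. We apply Jensen's inequality to \eqref{twopoint}, and then average over $x\in B(x_u,2A/T)$ and over $z$. The point $z'$ is then also distributed according to $Z_m$, so \eqref{Dmean} gives
\[
\sum_{j\geqslant1}w_j\int_{\cP_m}\Big(T^n\int_{B(x_u,2A/T)}E_{j,z}(x)^2\,dx\Big)dZ_m(z)\ll T.
\]
Finally, $E_{j,z}$ is an eigenfunction of frequency $\lambda_j$. If $\lambda_j\leqslant T$, then after rescaling the ball by $T$ it solves a uniformly elliptic equation with uniformly smooth coefficients. Interior estimates bound $\cR_j(z)^2$ by a constant times the expression in parentheses.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:local}}\label{sec:proof}

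Let $0<\xi\leqslant1$ be a constant, to be chosen in terms of $A$ and $\eta$. We take $T$ large in terms of $\xi$, and implied constants are independent of $\xi$ unless indicated. Define $P$ by
\[
P^{\nu(n-1)}=\xi T^{n-2},
\]
and let $\cS$ be the set of admissible primes with norm in $[P/2,P]$. If $m$ is a product of two elements of $\cS$, then
\begin{equation}\label{sizes}
h(m)\asymp\xi T^{n-2},\qquad X=(\Nm m)^\nu\leqslant T^{2-2/(n-1)}.
\end{equation}

\subsection{Large periods}

Put $\mu_j=T^{-n}Z_1(\phi_j)^2$. For small $\epsilon>0$ let
\[
J=\{j:\ \epsilon T\leqslant\lambda_j\leqslant c_0T,\ \ w_j\geqslant\epsilon/T,\ \ \mu_j>0\}.
\]
We give $J$ the weights $\mu_j$, and $\cS$ the uniform probability measure. The total weight of $J$ is $O(1)$, by Lemma \ref{lem:weyl}.

\begin{lemma}\label{lem:good}
There are $\epsilon,c_1,c_2>0$, independent of $\xi$, such that the set
\[
\mathcal G=\{(j,\varpi,\varpi')\in J\times\cS^2:\ \varpi\neq\varpi',\ \ |a_j(\varpi)|\geqslant c_1,\ \ |a_j(\varpi')|\geqslant c_1\}
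\]
has measure at least $c_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:weyl} and Proposition \ref{prop:distinction}, the indices $j\notin J$ with $\lambda_j\leqslant c_0T$ have total weight $O(\epsilon^n+\epsilon)$. We apply Lemma \ref{lem:moments} with $S=c_0T$, which \eqref{sizes} permits. By the fourth moment bound and the Cauchy--Schwarz inequality, these indices contribute $O(\epsilon^{1/2})$ to $\sum\mu_ja_j(\varpi)^2$. So for a small fixed $\epsilon$ and all $\varpi\in\cS$,
\[
\sum_{j\in J}\mu_ja_j(\varpi)^2\gg1,\qquad\sum_{j\in J}\mu_ja_j(\varpi)^4\ll1.
\]
If $c_1$ is small, the indices with $|a_j(\varpi)|\geqslant c_1$ still contribute $\gg1$ to the first sum. By Cauchy--Schwarz they have total weight $\gg1$.

Let $q_j$ be the proportion of $\varpi\in\cS$ with $|a_j(\varpi)|\geqslant c_1$. We have shown that $\sum_{j\in J}\mu_jq_j\gg1$, and hence $\sum_{j\in J}\mu_jq_j^2\gg1$. Removing the diagonal $\varpi=\varpi'$ costs $O(1/|\cS|)$.
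\end{proof}

\subsection{Isolated points}

Put $A'=A/\epsilon$, and let $m$ be a product of two distinct elements of $\cS$. We call $(\Lambda,u)\in\cP_m$ \emph{isolated} if there is no $u'\in\Lambda$ with $0<\dist(x_u,x_{u'})\leqslant2A'/T$ such that $(\Lambda,u')\in\cP_{m'}$ for some product $m'$ of two elements of $\cS$.

\begin{lemma}\label{lem:isolated}
The points of $\cP_m$ that are not isolated have $Z_m$-measure $O_A(T^{-1/(n-1)})$.
\end{lemma}

\begin{proof}
Let $u'$ be as in the definition, and put $\rho=(X^{1/2}/T)^{1/d}$. As $\Nm Q(u')\asymp X$, there is a unit multiple $v$ of $u'$ with $|Q(v)_1|\asymp T^2\rho^2$ and $Q(v)_i\asymp\rho^2$ for $i\geqslant2$. Then $\|v\|_{x_{u'}}\asymp\rho$, so $\|v\|_{x_u}\ll_A\rho$ by \eqref{compare}. Also $v\notin Fu$. By Lemma \ref{lem:count}, the measure in question is
\[
\ll_A\rho^{d(n-1)}X^{1/2}=\frac{h(m)}{T^{n-2}}\cdot\frac{X^{1/2}}T,
\]
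and we apply \eqref{sizes}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

We define $\cR_j$ with $A'$ in place of $A$. For $(j,\varpi,\varpi')\in\mathcal G$ we write $m=\varpi\varpi'$. By \eqref{mult} and \eqref{sizes},
\[
Z_m(\phi_j)^2\gg h(m)^{-1}T^n\mu_j\gg\xi^{-1}T^2\mu_j.
\]
On the other hand $w_j\geqslant\epsilon/T$ on $J$, so Proposition \ref{prop:variance} gives $\sum_{j\in J}Z_m(\cR_j^2)\ll_AT^2$ for every $m$. Therefore
\begin{equation}\label{ratio}
\frac1{|\cS|^2}\sum_{(j,\varpi,\varpi')\in\mathcal G}\mu_j\,\frac{Z_m(\cR_j^2)}{Z_m(\phi_j)^2}\ll_A\xi.
\end{equation}

Consider the quadruples $(j,\varpi,\varpi',z)$ with $(j,\varpi,\varpi')\in\mathcal G$ and $z\in\cP_m$, where $z$ is weighted by $Z_m$. We call a quadruple \emph{good} if
\begin{enumerate}[label=(\roman*)]
\item\label{g1} $z$ is isolated, $z\in Y_L$, and $|\overline\phi_j(z)|\geqslant|Z_m(\phi_j)|$;
\item\label{g2} $\cR_j(z)\leqslant\epsilon^2\eta\,|Z_m(\phi_j)|$.
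\end{enumerate}
The number $Z_m(\phi_j)$ is a convex combination of the averages of $\phi_j$ over the genera. So for each triple there is a genus on which $|\overline\phi_j|\geqslant|Z_m(\phi_j)|$. By Lemmas \ref{lem:genus}, \ref{lem:good} and \ref{lem:isolated}, the quadruples satisfying \ref{g1} have measure at least a constant $c_3>0$. By \eqref{ratio} and Markov's inequality, those violating \ref{g2} have measure $O_A(\xi\eta^{-2})$. We fix $\xi$ so that this is at most $c_3/2$.

The good quadruples now have measure at least $c_3/2$. As $J$ has total weight $O(1)$, there is a single $j\in J$ for which the good triples $(\varpi,\varpi',z)$ have measure $\gg1$. Each point of $\cP_m$ has mass $O(1/h(m))$ by Lemma \ref{lem:recursion}. The sets $\cP_m$ are disjoint, and each arises from two ordered pairs $(\varpi,\varpi')$. The number of distinct points $z\in Y_L$ that occur for this $j$ is therefore
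\[
\gg|\cS|^2\,\xi T^{n-2}\gg_\xi T^{(n-2)\left(1+\frac2{\nu(n-1)}\right)}(\log T)^{-2}=T^{\delta_n}(\log T)^{-2}.
\]

Let $\phi$ be the pullback of $\phi_j$ under $M\to Y_L$, and let $\lambda=\lambda_j\in[\epsilon T,T]$. Choose a lift $x\in\HH^n$ of each of these points $z$, and put $c_x=\overline\phi_j(z)\neq0$. The lifts are inequivalent under $\Gamma$, which acts freely. As the points are isolated and $A/\lambda\leqslant A'/T$, the balls $B(x,A/\lambda)$ embed disjointly in $M$. On each of them, \ref{g1} and \ref{g2} give
\[
\lambda^{-k}|\nabla^kE_{j,z}|\leqslant\epsilon^{-2}\cR_j(z)\leqslant\eta|c_x|\qquad(k=0,1,2).
\]
This proves Theorem \ref{thm:local}.\qed

\subsection{Proof of Theorem \ref{thm:main}}

As $\lambda\to\infty$, the function $\varphi_\lambda(r/\lambda)$ converges locally uniformly to the Euclidean spherical function $\mathcal J(r)=\Gamma(n/2)(2/r)^{n/2-1}J_{n/2-1}(r)$. Fix $r_1>0$ with $\mathcal J(r_1)<0$, and apply Theorem \ref{thm:local} with $A=r_1+1$ and $\eta=|\mathcal J(r_1)|/2$. For large $T$, the function $\phi/c_x$ is positive at $x$ and negative on the sphere of radius $r_1/\lambda$ about $x$. The nodal domain containing $x$ therefore lies inside $B(x,A/\lambda)$. The balls are disjoint, so these nodal domains are distinct, and $\mathcal N(\phi)\gg\lambda^{\delta_n}(\log\lambda)^{-2}$.\qed

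\end{document}
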